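\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Whit}{\mathrm{Whit}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\se}{\mathsf e}
\newcommand{\sR}{\mathsf R}
\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BG}{\mathbb G}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
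\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\ff}{\mathbf f}
\newcommand{\oOmega}{\mathring\Omega}
\newcommand{\RG}{R\Gamma_c}
\newcommand{\hbart}{{[\![\hbar]\!]}}
\newcommand{\hbarl}{{(\!(\hbar)\!)}}

\begin{document}

\title[Whittaker factorization algebras]{On Whittaker factorization algebras at arbitrary quantum parameters and for Kac--Moody groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the direct image of the twisted Whittaker sheaf on the Zastava space is the factorization algebra of Lusztig's quantum group with divided powers. For simple groups this holds at every quantum parameter, and with integral or modular coefficients. For symmetrizable Kac--Moody groups it holds, in each weight, outside an explicit finite set of roots of unity, and this restriction cannot be dropped.
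\end{abstract}

\maketitle

\section*{Introduction}

\ssec{Background}

\sssec{}
Let $G$ be a simple simply-connected group and $q$ a quantum parameter. The open Zastava space of $G$ carries the tensor product of an exponential sheaf and a Kummer sheaf determined by $q$. Its $!$-direct image to the space $\Conf$ of colored divisors is a factorization algebra $\Omega_\Whit$. This is the object $\Omega^{\rm Lus}_{q,\Whit}$ of \cite{Ga}, which governs the Whittaker side in Gaitsgory's approach to the Fundamental Local Equivalence.

The main theorem of \cite{Ga} identifies $\Omega_\Whit$ with the factorization algebra of Lusztig's quantum group. It assumes that the coefficients have characteristic $0$ and that $q$ \emph{avoids small torsion}: its value on a long coroot must have order greater than the lacing number $d$.

The non-torsion case goes back to \cite{Ga1}, and the untwisted case was treated by Raskin \cite{Ra}. For non-degenerate $q$ the theorem is equivalent to the vanishing of a sub-top cohomology group. Lysenko conjectured this vanishing for all non-degenerate $q$ and proved it in most cases \cite[Sect.~1.1]{Ly}.

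\sssec{}
In \cite{Ga}, Lusztig's algebra is defined by duality from the form generated by the Chevalley generators. With that definition some hypothesis is needed: Gaitsgory found a counterexample for $G_2$ at a parameter of order $2$. We use Lusztig's original form, generated by divided powers, and find that then no hypothesis on $q$ is needed.

\ssec{What is proved here?}

\sssec{}
Let $(I,\cdot)$ be any Cartan datum \cite[1.1.1]{Lus}, and let $G$ be the Kac--Moody group with simple coroots $\alpha_i$, $i\in I$. For $\lambda=\sum n_i\alpha_i$ with $n_i\geq0$, put
$$|\lambda|=\sum n_i,\qquad d_\lambda=\tfrac12\lambda\cdot\lambda,\qquad d_i=d_{\alpha_i},\qquad c(\lambda)=d_\lambda-\sum n_id_i.$$
The quantum parameter is $q(\lambda)=\zeta^{d_\lambda}$, where $\zeta$ is the monodromy of a Kummer sheaf with coefficients in $\se$.

Call $\zeta$ \emph{$\lambda$-admissible} if $1-\zeta^{c(\beta)}$ is invertible for every $\beta$ such that
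\begin{equation}\label{e:imag}
0<\beta\leq\lambda,\qquad \beta\cdot\alpha_i\leq0\ \text{ for all }i.
\end{equation}
In finite type there are no such $\beta$, so \emph{every $\zeta$ is admissible}. In general \eqref{e:imag} implies $c(\beta)<0$. Over a field, therefore, only finitely many roots of unity are excluded for each $\lambda$.

\sssec{}
In Sect.~\ref{ss:div} we construct a factorization algebra $\Omega_\dv$ from the Cartan datum and $\zeta$ alone. It is the divided power counterpart of the construction in \cite[Sect.~1.7]{Ga}. The first theorem holds in each of the sheaf theories of Sect.~\ref{ss:conv}.

\begin{mainthm}\label{t:A}
Let $\se$ be a field and let $\zeta$ be $\lambda$-admissible. Then $\Omega^\lambda_\Whit\simeq\Omega^\lambda_\dv$, compatibly with factorization. If $\zeta$ is not a root of unity, this perverse sheaf is the Goresky--MacPherson extension of its restriction to the locus of distinct points.
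\end{mainthm}

Let $\CA=\BZ[v^{\pm1}]$. Let $\ff$ be Lusztig's algebra over $\BQ(v)$ attached to $(I,\cdot)$, and $\ff_\CA$ its $\CA$-subalgebra generated by the divided powers $\theta_i^{(n)}$ \cite[Ch.~1]{Lus}.

\begin{mainthm}\label{t:B}
Work in the classical topology. Let $\se$ be any commutative $\CA$-algebra in which $\zeta=v^2$ is $\lambda$-admissible. In weights $\leq\lambda$, the hyperbolic stalks of $\Omega_\Whit$ are finitely generated projective modules in degree $0$, and the Hopf algebra formed by their duals is $\se\otimes_\CA\ff_\CA$.
\end{mainthm}

\sssec{}
For simple $G$ we normalize $\min d_i=1$, so $q$ is non-degenerate exactly when $\zeta^d\neq1$. The next theorem gives the exact range of the statements of \cite{Ga}, with the definitions used there. It settles the remaining cases of Lysenko's conjecture.

\begin{mainthm}\label{t:C}
Let $G$ be simple, $\zeta^d\neq1$, and $\se$ a field of characteristic $0$. The sub-top cohomology vanishing, and the isomorphisms $\Omega^?_{q,\Whit}\simeq\Omega^?_q$ of \cite[Sect.~6.2]{Ga} for $?={\rm Lus,DK,sml}$, hold if and only if $(G,\zeta)\neq(G_2,-1)$.
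\end{mainthm}

The small version can also be identified at every root of unity. Let $\theta_\beta$ denote Lusztig's root vectors for a fixed convex order.

\begin{mainthm}\label{t:D}
Let $G$ be simple, let the ground field and $\se$ be $\BC$, and let $\zeta=v^2$ be any root of unity. Then $\Omega^{\rm sml}_{q,\Whit}$ is the factorization algebra of the Hopf subalgebra of $\BC\otimes_\CA\ff_\CA$ spanned by the ordered monomials
$$\prod_\beta\theta_\beta^{(m_\beta)},\qquad 0\leq m_\beta<\ord(\zeta^{d_\beta}).$$
\end{mainthm}

For the structure of small quantum groups at very small orders, see \cite{Le}.

\sssec{}
One would like to delete admissibility in infinite type too. This is impossible: every root of unity $\zeta\neq1$ gives a counterexample to Theorems \ref{t:A} and \ref{t:B} for some datum of rank two (Sect.~\ref{ss:counter}). We do not determine $\Omega_\Whit$ at non-admissible parameters in general.

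\ssec{Idea of the proof: Euclidean division}

\sssec{}
The arguments of \cite{Ga,Ly} estimate the $*$-fibers of $\Omega_\Whit$. Generation by divided powers is instead a property of the $!$-fibers, and these are the compactly supported cohomology of the \emph{whole} open Zastava space. We bound them by projecting to a minimal partial flag variety. Each stratum that contributes is, up to affine bundles, the product of a smaller Zastava space and a space of coprime pairs of polynomials. Division with remainder on the second factor gains one cohomological degree. This argument uses no quantum groups.

\sssec{}
Reduction to rank one is a familiar device. It underlies Demazure's proof of Bott's theorem, and the functional equations for metaplectic Whittaker functions and multiple Dirichlet series; see \cite{PP,SW} for the Kac--Moody case. Based maps to Kac--Moody flag schemes were studied in \cite{BFG}. Formula \eqref{e:F} is due, in finite type, to \cite{BDF}. The dictionary between Hopf algebras and sheaves on $\Conf$ comes from \cite{BFS,GL,KaSc}; we reprove the part of it that we need over rings.

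\ssec{Plan of the paper}
Sect.~\ref{s:Z} collects the geometry. Sect.~\ref{s:Om} defines $\Omega_\Whit$ and bounds its $*$-fibers. Sect.~\ref{s:rk} proves the main estimate on $!$-fibers. Theorems \ref{t:A} and \ref{t:B} are proved in Sects.~\ref{s:A} and \ref{s:B}, and Theorems \ref{t:C} and \ref{t:D} in Sect.~\ref{s:fin}.

\ssec{Conventions}\label{ss:conv}

\sssec{}
The ground field $k$ is algebraically closed. In infinite type we take $k=\BC$. We use any of the following sheaf theories:
\begin{itemize}
\item sheaves in the classical topology, for $k=\BC$;
\item \'etale sheaves, for $\operatorname{char}k>0$, with coefficients in $\overline\BQ_\ell$ or in a large enough finite field of characteristic $\ell\neq\operatorname{char}k$;
\item holonomic D-modules, for $\operatorname{char}k=0$.
\end{itemize}
The Kummer sheaf is denoted $\Psi_\zeta$. For D-modules, $\zeta\in k/\BZ$ is written multiplicatively, and invertibility of $1-\zeta^c$ means $\zeta^c\neq1$. Until Sect.~\ref{s:B}, $\se$ is a field.

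\sssec{}
Our curve is $\BA^1$ with coordinate $z$, which trivializes the gerbes of \cite{Ga}. Our $\lambda$ is the $-\lambda$ of that paper, and its section numbers refer to the arXiv version. We write $\langle\lambda,\check\alpha_i\rangle=\lambda\cdot\alpha_i/d_i$ and $\supp\lambda=\{i:n_i>0\}$. For a monic polynomial $Q$, the resultant $\Res(Q,P)$ is the product of the values of $P$ at the roots of $Q$.

\section{Zastava spaces}\label{s:Z}

In this section we describe the open Zastava space in polynomial coordinates, uniformly in the Cartan datum.

\ssec{Based maps}

\sssec{}
We recall some facts about Kashiwara's flag scheme $\CB$; see \cite{Kas} and \cite[Sect.~2]{BFG}. In finite type it is the flag variety. It embeds in $\prod_i\BP(V_i)$, where $V_i$ is the $i$-th fundamental Weyl module, completed along its weight grading. Let $o\in\CB$ be given by the highest weight lines.

Let $N$ be the pro-unipotent group of lowering operators. Its orbits $\CB_w$ are indexed by the Weyl group, and $N\simeq N\cdot o=\CB_1$. The union of the orbits in a lower Bruhat ideal is open.

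For each $i$ a copy $SL_2^i$ of $SL_2$ acts on $\CB$. It normalizes the kernel $N^i$ of the $i$-th simple root coordinate $N\to\BG_a$. Its raising subgroup $x_i(t)$ fixes $o$, and
\begin{equation}\label{e:Bruhat}
x_i(t)\CB_w\subset\CB_{s_iw}\qquad\text{if } s_iw<w,\ t\neq0.
\end{equation}

Let $\xi_i,\eta_i$ be the coordinates on $V_i$ along the highest weight vector and along its image under the $i$-th lowering operator. The group $SL_2^i$ acts on $(\xi_i,\eta_i)$ by its standard representation and fixes $\xi_j$ for $j\neq i$. The section $\xi_i$ is $N$-invariant, and it vanishes on $\CB_w$ exactly when $s_i\leq w$. On $\CB_1$, the function $\eta_i/\xi_i$ is the $i$-th simple root coordinate.

Forgetting the line in $V_i$ gives a $\BP^1$-bundle $\CB\to\CB^i$. It is the projectivization of a rank two subbundle $\CE_i$ of the trivial bundle with fiber $V_i$. At the base point, $\xi_i,\eta_i$ are coordinates on the fiber of $\CE_i$.

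\sssec{}
Let $Z^\lambda$ be the scheme of maps $\phi:\BP^1\to\CB$ of degree $\lambda$ with $\phi(\infty)=o$. It is of finite type, by a theorem of Joseph \cite[Appendix]{BFG}. Such a map is given by nowhere vanishing $V_i$-valued polynomials $\sigma_i$ of degree $n_i$, whose leading coefficients are the highest weight vectors. Put
$$Q_i=\xi_i(\sigma_i),\qquad R_i=\eta_i(\sigma_i).$$
Then $Q_i$ is monic of degree $n_i$, and $\deg R_i<n_i$. The $Q_i$ define a map
$$\pi:Z^\lambda\to\Conf^\lambda=\prod_i\BA^{(n_i)}.$$
Let $\chi_i$ be the coefficient of $z^{n_i-1}$ in $R_i$, that is, the sum of the finite residues of $R_i/Q_i$. Put $\chi=\sum\chi_i$.

\sssec{}
The spaces $Z^\lambda$ factorize over disjoint divisors \cite[Sect.~2]{BFG}. If we write $\phi=n(z)\cdot o$ with $n$ a rational map to $N$, factorization glues the principal parts of $n$. In particular it adds the functions $R_i/Q_i$, and so it adds the functions $\chi$.

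Let $U\subset\Conf^\lambda$ be the open set where the $Q_i$ are pairwise coprime. The space $Z^{n\alpha_i}$ consists of based maps to $\BP^1$. Hence, by factorization, $\pi^{-1}(U)$ is the space of all collections $(Q_i,R_i)$ with $(Q_i)\in U$ and $\Res(Q_i,R_i)\neq0$ for all $i$.

\begin{lem}\label{l:move}
Every orbit in $Z^\lambda$ of the group generated by the $x_i(t)$ meets $\pi^{-1}(U)$. Hence $Z^\lambda$ is smooth and irreducible of dimension $2|\lambda|$.
\end{lem}

\begin{proof}
A based map $\phi$ leaves $\CB_1$ at finitely many points. Let $W(\phi)$ be the finite Bruhat ideal generated by the $w$ for which $\phi$ meets $\CB_w$. Choose $\phi$ in its orbit with $W(\phi)$ minimal.

Suppose that $W(\phi)$ has a maximal element $w$ of length $\geq2$, and choose $i$ with $s_iw<w$. By openness of the union of cells and properness of $\BP^1$, we have $W(x_i(t)\phi)\subset W(\phi)$ for general $t$. If $x_i(t)\phi(y)\in\CB_w$, then \eqref{e:Bruhat} shows that $\phi(y)\in\CB_w\cup\CB_{s_iw}$ and that $y$ determines $t$. There are finitely many such $y$, since $s_iw\neq1$. So $w\notin W(x_i(t)\phi)$ for general $t$, contradicting minimality.

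Thus $\phi$ meets only cells of length $\leq1$, which means that $\pi(\phi)\in U$. The last assertion follows because the $x_i(t)$ preserve connected components.
\end{proof}

\ssec{The function $F$}

\sssec{}
Put $\Pi_i=\prod_{j\neq i}Q_j^{-\langle\alpha_j,\check\alpha_i\rangle}$. Comparing weights, we see that $\xi_i\wedge\eta_i$ and $\prod_{j\neq i}\xi_j^{-\langle\alpha_j,\check\alpha_i\rangle}$ are sections of the same line bundle $\det\CE_i^\vee$. Both are $N$-invariant and non-zero, so they are proportional.

Hence $\deg\phi^*\CE_i=-\deg\Pi_i$. Moreover, if $(\sigma_i,\tau)$ is a basis of $\phi^*\CE_i|_{\BA^1}$, then after rescaling $\tau$ we have
\begin{equation}\label{e:det}
Q_i\,\eta_i(\tau)-R_i\,\xi_i(\tau)=\Pi_i.
\end{equation}
Evaluating at the roots of $Q_i$ gives, on $\pi^{-1}(U)$,
\begin{equation}\label{e:Fi}
F_i:=\frac{\Res(Q_i,R_i)}{\Res(Q_i,\Pi_i)}=\pm\Res(Q_i,\xi_i(\tau))^{-1}.
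\end{equation}

\sssec{}
Order $I$, and define on $\pi^{-1}(U)$
\begin{equation}\label{e:F}
F=\prod_i\Res(Q_i,R_i)^{d_i}\prod_{i<j}\Res(Q_i,Q_j)^{\alpha_i\cdot\alpha_j}.
\end{equation}
For each $i$, the function $F$ is $\pm F_i^{d_i}$ times a function of the $\sigma_j$ with $j\neq i$.

\begin{lem}
The function $F$ is regular and invertible on $Z^\lambda$.
\end{lem}

\begin{proof}
By Lemma \ref{l:move}, it suffices to show that the rational function $F$ is invariant under each $x_j(t)$. This transformation sends $(Q_j,R_j)$ to $(Q_j+tR_j,R_j)$, so it preserves $\Res(Q_j,R_j)$.

Let $i\neq j$. Then $Q_i$ and $\xi_i(\tau)$ are preserved. The transformed basis satisfies \eqref{e:det} up to a scalar. That scalar is a polynomial in $t$ without zeros, so it equals $1$. By \eqref{e:Fi}, $F_i$ is invariant, and hence so is $\Res(Q_i,R_i)^{d_i}\Res(Q_i,Q_j)^{\alpha_i\cdot\alpha_j}$. The remaining factors of $F$ do not change.
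\end{proof}

\sssec{}\label{sss:sym}
Suppose that the divisor consists of distinct points $z_a$ with colors $\alpha_a$, and let $u_a$ be the residue at $z_a$ of the corresponding $R_i/Q_i$. Then
\begin{equation}\label{e:gen}
\chi=\sum_a u_a,\qquad F=\pm\prod_a u_a^{d_{\alpha_a}}\prod_{a<b}(z_a-z_b)^{\alpha_a\cdot\alpha_b}.
\end{equation}
By density, $F$ is multiplicative under factorization, up to an invertible function of the two divisors.

We will use three symmetries. Translation of $z$ preserves $F$ and $\chi$. The adjoint torus $\BG_m^I$ preserves $\pi$, multiplies $R_i$ by $t_i$, and multiplies $F$ by $\prod t_i^{d_in_i}$. Finally, dilation of $z$, corrected by the torus so as to fix the $u_a$, preserves $\chi$ and multiplies $F$ by $t^{c(\lambda)}$.

\ssec{The central fiber}

Let $Z_0^\lambda$ be the fiber of $\pi$ where $Q_i=z^{n_i}$ for all $i$. In finite type it is $S^0\cap S^{-,-\lambda}$. Its dimension is computed in \cite{BFG} in finite and affine types. We need only the following bound, and we include a proof. The inductive step is a version of the crystal operator of \cite{BG}.

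\begin{lem}\label{l:dim}
Let $C$ be an irreducible component of $Z_0^\lambda$, with $\lambda\neq0$. Then $\dim C\leq|\lambda|$. In case of equality, some $\chi_i$ is not identically zero on $C$.
\end{lem}

\begin{proof}
Suppose that all $R_i$ vanish on $C$. Then each $x_i(t)$ maps $C$ into $Z_0^\lambda$, hence into $C$. By Lemma \ref{l:move}, $C$ meets $\pi^{-1}(U)$, where $R_i$ is coprime to $Q_i$. This is absurd.

So for some $i$ and $m\geq1$, on a dense open $C'\subset C$ we have $R_i/Q_i=R'/z^m$ with $\deg R'<m$ and $R'(0)\neq0$. Let $a,b$ be the polynomials with $az^m+bR'=1$ and $\deg b<m$, and put
$$g=\begin{pmatrix}a&b\\-R'&z^m\end{pmatrix}\in SL_2^i(k[z]).$$
The map $g\phi:\BA^1\to\CB$ has $i$-th coordinates $(z^{n_i-m},0)$, and its other $Q_j$ are unchanged. Thus $g\phi=n\cdot o$ with $n\in N(k[z^{\pm1}])$.

Since $N$ is pro-unipotent, there is a unique factorization $n=n_+n_-$ with $n_+\in N(k[z])$, $n_-\in N(k[z^{-1}])$ and $n_-(\infty)=1$. This also holds in families. Then $\phi'=n_-\cdot o$ lies in $Z_0^{\lambda-m\alpha_i}$. Moreover $n_+\in N^i(k[z])$, because the $i$-th simple root coordinate of $n$ is zero.

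The resulting morphism
$$C'\to\BA^m\times Z_0^{\lambda-m\alpha_i},\qquad\phi\mapsto(R',\phi'),$$
is injective. Indeed, $g$ normalizes $N^i(k[z])$, so two maps with the same image differ by an element of $N(k[z])$. Both are based, so they are equal. By induction $\dim C\leq|\lambda|$. If equality holds, then $C'$ dominates $\BA^m$, on which $\chi_i$ is a coordinate.
\end{proof}

\section{The direct image of the Whittaker sheaf}\label{s:Om}

In this section we define $\Omega_\Whit$ and prove the easier of our two estimates.

\ssec{Exponential sheaves}

\sssec{}
For a variety $V$ with functions $F:V\to\BG_m$ and $\chi:V\to\BA^1$, write $\CL=F^*\Psi_\zeta\otimes\chi^*\exp$. We use the following standard facts.
\begin{itemize}
\item[(E1)] The K\"unneth formula for $!$-direct images holds on a product equipped with the product of the functions $F$ and the sum of the functions $\chi$.
\item[(E2)] We have $\RG(\BA^1,\exp)=0$. For any Kummer sheaf $\Psi$, the complex $\RG(\BG_m,\Psi\otimes\exp)$ is free of rank one in degree $1$.
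\item[(E3)] If $V$ is smooth and affine of pure dimension $n$, then $\RG(V,\CL)\in D^{\geq n}$.
\item[(E4)] Suppose that $\BG_m$ acts on $V$, preserving $\chi$ and multiplying $F$ by $t^c$, where $\zeta^c\neq1$. Then $\RG(V,\CL)=0$.
\end{itemize}
For (E4), note that the action identifies the constant complex on $\BG_m$ with fiber $\RG(V,\CL)$ with its twist by $\Psi_{\zeta^c}$.

\sssec{}
In the classical topology we take $\exp$ to be the constant sheaf on the closed half-plane $\operatorname{Re}t\geq0$. Then (E2) and (E4) are immediate.

We use (E1) and (E3) only when $\BG_m$ acts along the fibers, with $\chi$ of weight one and $F$ homogeneous. In that case the direct image of $F^*\Psi_\zeta$ along $\chi$ is monodromic, and the direct image of $\CL$ is a fiber of its Fourier--Sato transform. So (E1) and (E3) follow from Artin vanishing and the compatibility of that transform with products and with perversity \cite[Sects.~3.7, 10.3]{KS}. The K\"unneth map is restriction to a product of half-planes, so it is associative and symmetric, and is an isomorphism with integral coefficients as well. Under Riemann--Hilbert, this construction agrees with the one for D-modules \cite{Bry}.

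\ssec{The factorization algebra and its fibers}

\sssec{}
Set
$$\Omega^\lambda_\Whit=\pi_!(\CL)[2|\lambda|].$$
By (E1) and Sect.~\ref{sss:sym}, these complexes factorize, with a twist by a rank one local system on pairs of disjoint divisors.

Let $j$ be the embedding of the locus of distinct points in $\Conf^\lambda$. Choose bases of the lines in (E2). By \eqref{e:gen}, $j^*\Omega_\Whit$ is then the sheaf $\oOmega$: the sign local system, tensored with the pullback of $\Psi_\zeta$ under $\prod_{a<b}(z_a-z_b)^{\alpha_a\cdot\alpha_b}$, and shifted by $|\lambda|$.

In finite type, $\CL[2|\lambda|]$ is the Gauss sheaf of \cite[Sect.~5.4]{Ga} on the open Zastava space, up to the convention $\zeta\leftrightarrow\zeta^{-1}$. Indeed, by \cite[Sects.~1.3, 6.2]{Ga} the two agree on the dense open set where \eqref{e:gen} holds. Thus $\Omega_\Whit=\Omega^{\rm Lus}_{q,\Whit}$.

\sssec{}
Let $T_\lambda$ and $K_\lambda$ be the $*$-fiber and the $!$-fiber of $\Omega^\lambda_\Whit$ at $\lambda\cdot0$. Our complex is equivariant for dilations, up to a Kummer sheaf, and dilations contract $\Conf^\lambda$ to $\lambda\cdot0$. Base change and the contraction principle \cite[Lemma 6]{Br} give
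$$T_\lambda=\RG(Z_0^\lambda,\CL)[2|\lambda|],\qquad K_\lambda=\RG(Z^\lambda,\CL)[2|\lambda|].$$
By (E4), applied to dilations,
\begin{equation}\label{e:Cas}
K_\lambda=0\quad\text{if}\quad\zeta^{c(\lambda)}\neq1.
\end{equation}

\begin{prop}\label{p:stalk}
Let $\lambda\neq0$, and let $\zeta$ be arbitrary.
\begin{itemize}
\item[(a)] $T_\lambda\in D^{\leq-1}$.
\item[(b)] $T_{\alpha_i}\simeq\se[1]$, and $T_{n\alpha_i}=0$ for $n\geq2$.
\item[(c)] If $\zeta$ is not a root of unity, then $T_\lambda\in D^{\leq-|\supp\lambda|}$.
\end{itemize}
\end{prop}

\begin{proof}
For $J\subset\supp\lambda$, let $Z_J\subset Z_0^\lambda$ be the locus where $\chi_i\neq0$ exactly for $i\in J$. The torus action gives $Z_J\simeq\BG_m^J\times V_J$, with $\chi$ the sum of the coordinates on $\BG_m^J$. By (E1) and (E2),
$$\RG(Z_J,\CL)\in D^{\leq2\dim Z_J-|J|}.$$
By Lemma \ref{l:dim}, $\dim Z_J\leq|\lambda|$ and $\dim Z_\emptyset<|\lambda|$. This proves (a).

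If $i\in\supp\lambda\setminus J$, the $i$-th factor of the torus preserves $\chi|_{Z_J}$ and multiplies $F$ by $t^{d_in_i}$. So in case (c), only $J=\supp\lambda$ contributes, by (E4).

For (b), the fiber consists of the polynomials $R$ of degree $<n$ with $R(0)\neq0$. On it, $F=R(0)^{nd_i}$ and $\chi$ is the coefficient of $z^{n-1}$. Now apply (E2).
\end{proof}

\section{Reduction to rank one}\label{s:rk}

In this section we prove the estimate on which the paper rests.

\ssec{Statement of the estimate}

\begin{thm}\label{t:cost}
If $\zeta$ is $\lambda$-admissible, then $K_\lambda\in D^{\geq|\supp\lambda|}$.
\end{thm}

We deduce it from the following statement, in which $\zeta$ is arbitrary.

\begin{prop}\label{p:rk}
Suppose that $\langle\lambda,\check\alpha_i\rangle\geq1$. Then $K_\lambda$ has a finite filtration with subquotients of the form $K_{\lambda-p\alpha_i}\otimes C_p$, where $1\leq p\leq n_i$ and $C_p\in D^{\geq1}$.
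\end{prop}

\begin{proof}[Proof of Theorem \ref{t:cost}]
We use induction on $|\lambda|$, starting from $K_0=\se$. If $\lambda\neq0$ and $\langle\lambda,\check\alpha_i\rangle\leq0$ for all $i$, then $K_\lambda=0$ by admissibility and \eqref{e:Cas}. Otherwise apply Proposition \ref{p:rk}. Subtracting $p\alpha_i$ removes at most one element of the support, and $C_p$ contributes at least one degree.
\end{proof}

The rest of the section proves Proposition \ref{p:rk}.

\ssec{The stratification}

\sssec{}
For $\phi\in Z^\lambda$, let $\bar\phi$ be the induced map to $\CB^i$. Let $E\subset\bar\phi^*\CE_i$ be the subsheaf of sections $s$ such that $\eta_i(s)$ vanishes at $\infty$. It is a rank two bundle of degree $-\deg\Pi_i-1$, and $(\xi_i,z\eta_i)$ are coordinates on its fiber at $\infty$.

For $s\in H^0(E(m\infty))$, call the value of $z^{-m}s$ at $\infty$, written in these coordinates, the \emph{leading term} of $s$.

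The based lifts of $\bar\phi$ to $\CB$ with $i$-th degree $m$ are exactly the sections of $E(m\infty)$ that have no zero on $\BA^1$ and whose leading term has first coordinate $1$. The leading term is then $(1,\chi_i)$. This description is valid in families. All lifts have the same $\sigma_j$, and hence the same $\chi_j$, for $j\neq i$.

\sssec{}
Stratify $Z^\lambda$ by the splitting type $E\simeq\CO(a)\oplus\CO(b)$, $a\geq b$. When $a>b$ the subbundle $\CO(a)$ is canonical, and we subdivide according to whether its fiber at $\infty$ is spanned by $(0,1)$. This gives finitely many locally closed strata, which we take reduced. Over each of them the family $E$ is Zariski-locally constant.

Fix a non-empty stratum $\Sigma$. We will compute $\RG(\Sigma,\CL)$. Recall that pulling back to an affine-space bundle of rank $m$ shifts $\RG$ by $[-2m]$.

\ssec{Strata that do not contribute}

Suppose that $a=b$, or that $a>b$ and the fiber of $\CO(a)$ at $\infty$ is spanned by $(0,1)$. Consider the endomorphisms $\vartheta$ of $E$ that act at $\infty$ by $(x,y)\mapsto(0,x)$.

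If $a=b$ there is exactly one. If $a>b$ they are the maps $E/\CO(a)\to\CO(a)$ with a prescribed value at $\infty$. In both cases they form an affine space of dimension $a-b$, and they satisfy $\vartheta^2=0$.

So the pairs $(\phi,\vartheta)$ form an affine-space bundle $\widetilde\Sigma\to\Sigma$. The group $\BG_a$ acts on it by keeping $\bar\phi$ and $\vartheta$ fixed and sending $\sigma_i$ to $(1+t\vartheta)\sigma_i$. This action adds $t$ to $\chi$. Hence $\widetilde\Sigma\simeq\{\chi=0\}\times\BA^1$, with $\chi$ the second coordinate. The invertible function $F$ is constant along $\BA^1$. By (E2), $\RG(\Sigma,\CL)=0$.

\ssec{The remaining strata}

\sssec{}
Now suppose that $a>b$ and that the fiber of $\CO(a)$ is not spanned by $(0,1)$. Put $p=n_i+a$ and $r=n_i+b$. Then
$$p>r,\qquad p+r=2n_i-\deg\Pi_i-1=\langle\lambda,\check\alpha_i\rangle-1\geq0.$$
In particular $p\geq1$.

There is a unique $\sigma^0\in H^0(E(-a\infty))$ whose leading term has first coordinate $1$. It has no zeros, so it defines a lift $\phi^0\in Z^\mu$, where $\mu=\lambda-p\alpha_i$. In particular $p\leq n_i$.

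Conversely, the $i$-th section of any point of $Z^\mu$ spans a subbundle $\CO(a)$ of its bundle $E$, with quotient $\CO(b)$. Since $a>b$, this extension splits. So every point of $Z^\mu$ has a bundle $E$ of the kind under consideration.

The sections $\tau\in H^0(E(-b\infty))$ with leading term $(0,1)$ form an affine space of dimension $a-b$. Adding a choice of $\tau$ gives affine-space bundles $\widetilde\Sigma\to\Sigma$ and $\widetilde Z^\mu\to Z^\mu$ of the same rank. The pair $(\sigma^0,\tau)$ splits $E$, so we can write uniquely
$$\sigma_i=P\sigma^0+S\tau.$$
Here $P$ is monic of degree $p$ and $\deg S\leq r$. The absence of zeros of $\sigma_i$ means that $\Res(P,S)\neq0$. Since $p\geq1$, this forces $S\neq0$ and $r\geq0$.

Let $Y$ be the variety of all such pairs $(P,S)$. We have obtained an isomorphism
$$\widetilde\Sigma\simeq\widetilde Z^\mu\times Y.$$
Comparing leading terms gives $\chi(\phi)=\chi(\phi^0)+S_r$, where $S_r$ is the coefficient of $z^r$ in $S$.

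\begin{lem}\label{l:Fprod}
We have $F(\phi)=\pm F(\phi^0)\cdot\Res(P,S)^{d_i}$.
\end{lem}

\begin{proof}
Let $(Q,R)$, $(Q^0,R^0)$ and $(Q^\tau,R^\tau)$ be the values of $(\xi_i,\eta_i)$ on $\sigma_i$, $\sigma^0$ and $\tau$. The polynomial $Q^0R^\tau-R^0Q^\tau$ is monic, by our choice of leading terms, so it equals $\Pi_i$. Hence
$$Q=PQ^0+SQ^\tau,\qquad Q^0R-QR^0=S\,\Pi_i.$$

It suffices to work at a general point of the irreducible variety $\widetilde Z^\mu\times Y$. There $\phi^0$ lies over $U$, and $S$ is coprime to $Q^0$. Also $\phi$ lies over $U$, as one sees by varying the constant term of $P$. So we must show that $F_i(\phi)=\pm F_i(\phi^0)\Res(P,S)$.

The second identity gives
$$F_i(\phi)=\Res(Q,S)/\Res(Q,Q^0).$$
The polynomials $Q$ and $PQ^0$ are monic of the same degree and congruent modulo $S$, so
$$\Res(Q,S)=\Res(P,S)\Res(Q^0,S).$$
Since $Q\equiv SQ^\tau$ modulo $Q^0$,
$$\Res(Q,Q^0)=\pm\Res(Q^0,S)\Res(Q^0,Q^\tau).$$
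Thus $F_i(\phi)=\pm\Res(P,S)/\Res(Q^0,Q^\tau)$, and \eqref{e:Fi} for $\phi^0$ finishes the proof.
\end{proof}

\sssec{}
Equip $Y$ with the functions $\Res(P,S)^{d_i}$ and $S_r$. Both are homogeneous under scaling of $S$. By Lemma \ref{l:Fprod} and (E1),
$$\RG(\Sigma,\CL)[2|\lambda|]\simeq K_\mu\otimes C_p,\qquad C_p=\RG(Y,\CL)[2p].$$
It remains to prove that $\RG(Y,\CL)\in D^{\geq2p+1}$.

Stratify $Y$ by $s=\deg S$, where $0\leq s\leq r<p$. On each stratum divide with remainder:
$$P=MS+P',\qquad\deg P'<s.$$
The leading coefficient of $M$ is determined by $S$, and its other $p-s$ coefficients are arbitrary. Neither $\Res(P,S)$ nor $S_r$ depends on them. The coprime pairs $(S,P')$ form a smooth affine variety of dimension $2s+1$. By (E3), the cohomology of the stratum lives in degrees at least
$$2(p-s)+(2s+1)=2p+1.$$
This proves Proposition \ref{p:rk}. \qed

\section{Comparison with the divided power factorization algebra}\label{s:A}

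In this section we construct $\Omega_\dv$, prove Theorem \ref{t:A}, and show that its hypothesis cannot be omitted. Factor $j$ as $j''\circ j'$, where $j'':U\to\Conf^\lambda$. Both $j'$ and $j''$ are affine open embeddings.

\ssec{Perversity}

\begin{prop}\label{p:perv}
Let $\zeta$ be $\lambda$-admissible. Then $\Omega^\lambda_\Whit$ is perverse, its restriction to $U$ is $j'_!\oOmega$, and it has no non-zero subobject supported off $U$. If $\zeta$ is not a root of unity, it equals $j_{!*}\oOmega$.
\end{prop}

\begin{proof}
Consider the $m$-dimensional locus of divisors $\sum_{a=1}^m\lambda_a\cdot z_a$, with distinct $z_a$ and non-zero $\lambda_a$. By factorization and translation invariance, the $*$-fiber at such a point is $\bigotimes T_{\lambda_a}$ and the $!$-fiber is $\bigotimes K_{\lambda_a}$.

By Proposition \ref{p:stalk}(a) and Theorem \ref{t:cost}, these lie in degrees $\leq-m$ and $\geq m$, respectively. This gives perversity. Proposition \ref{p:stalk}(b) describes the restriction to $U$. Off $U$, some $\lambda_a$ has at least two colors, so the $!$-fiber lies in degrees $\geq m+1$. This excludes subobjects supported there.

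Finally, let $\zeta$ be non-torsion and $|\mu|\geq2$. Then $T_\mu\in D^{\leq-2}$ by Proposition \ref{p:stalk}(b,c). Also $K_\mu\in D^{\geq2}$: use \eqref{e:Cas} if $\mu=n\alpha_i$, where $c(\mu)=d_in(n-1)\neq0$, and Theorem \ref{t:cost} otherwise. These strict inequalities characterize $j_{!*}$.
\end{proof}

\ssec{Construction of $\Omega_\dv$}\label{ss:div}

\sssec{}
We use sheaves over $\se\hbart$ and $\se\hbarl$, as in \cite[Appendix A]{Ga}. For finite $\se$ these are the usual adic sheaves. Deform $\zeta$ to $\zeta(1+\hbar)$; for D-modules, add $\hbar$ to the exponent.

The deformed parameter is non-torsion, and the preceding proofs apply over $\se\hbarl$. So Proposition \ref{p:perv} gives $j'_!\oOmega_\hbarl=j'_{!*}\oOmega_\hbarl$. Put $\CM=j''_*j'_!\oOmega_\hbart$. This is an $\hbar$-flat perverse sheaf, and $\CM[\hbar^{-1}]$ contains $j_{!*}\oOmega_\hbarl$. Define
$$\Omega_{\dv,\hbar}=\CM\cap j_{!*}\oOmega_\hbarl,\qquad\Omega_\dv=\Omega_{\dv,\hbar}/\hbar.$$
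All these operations respect factorization. The construction makes sense for every $\zeta$. The quotient $\CM/\Omega_{\dv,\hbar}$ is torsion-free, so $\Omega_\dv$ embeds in $j''_*j'_!\oOmega$ and has no subobject supported off $U$.

\begin{lem}\label{l:uniq}
Let $\CF$ be an $\hbar$-flat perverse sheaf with $\CF|_U=j'_!\oOmega_\hbart$ and $\CF[\hbar^{-1}]=j_{!*}\oOmega_\hbarl$. Suppose that $\CF/\hbar$ has no non-zero subobject supported off $U$. Then the adjunction map $\CF\to\CM$ identifies $\CF$ with $\Omega_{\dv,\hbar}$.
\end{lem}

\begin{proof}
The map is injective after inverting $\hbar$, hence injective. By hypothesis it is also injective modulo $\hbar$. Since $\CM$ is flat, the cokernel is torsion-free. Therefore $\CF=\CM\cap\CF[\hbar^{-1}]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
Let $\CF$ be the version of $\Omega^\lambda_\Whit$ over $\se\hbart$. Its derived reduction modulo $\hbar$ is perverse, so $\CF$ is perverse and flat. Proposition \ref{p:perv}, applied over $\se$ and over $\se\hbarl$, gives the hypotheses of Lemma \ref{l:uniq}. The isomorphism so obtained comes from adjunction, so it respects factorization. The last assertion of the theorem is part of Proposition \ref{p:perv}.
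\end{proof}

In finite type all these constructions are \'etale local on the curve. So Theorem \ref{t:A} holds for the gerbe-twisted sheaves of \cite{Ga} on any smooth curve.

\ssec{A counterexample in infinite type}\label{ss:counter}

Let $\zeta\neq1$ satisfy $\zeta^b=1$, with $b\geq2$. Take
$$I=\{1,2\},\qquad d_1=d_2=1,\qquad\alpha_1\cdot\alpha_2=-b,\qquad\lambda=\alpha_1+\alpha_2.$$
Then $c(\lambda)=-b$, so $\zeta$ is not $\lambda$-admissible.

By \eqref{e:F}, $\chi_1\chi_2=F\cdot(z_1-z_2)^b$. Thus $\chi_1\chi_2=0$ on $Z_0^\lambda$. In the proof of Proposition \ref{p:stalk}, the stratum $Z_I$ is therefore empty. Every other $Z_J$ has zero cohomology by (E4), because $\zeta\neq1$. Hence $\Omega^\lambda_\Whit=j_!\oOmega$.

Since $\zeta^b=1$, the sheaf $\oOmega$ is constant here. So $j_!\oOmega$ has a non-zero subobject supported on the diagonal, and it is not isomorphic to $\Omega^\lambda_\dv$. Also $H^1(K_\lambda)\neq0$. By the proof of Lemma \ref{l:dict}(b) below, the associated Hopf algebra has a generator in weight $\lambda$, which $\se\otimes_\CA\ff_\CA$ does not have.

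\section{The Hopf algebra of $\Omega_\Whit$}\label{s:B}

In this section we work in the classical topology and prove Theorem \ref{t:B}. Fix $\lambda$; all weights below are $\leq\lambda$. Let $\sR$ be obtained from $\CA$ by inverting $1-v^{2c(\beta)}$ for all $\beta$ as in \eqref{e:imag}. In finite type $\sR=\CA$. The constructions below commute with extension of scalars, so we may take $\se=\sR$.

\ssec{Product and coproduct}

\sssec{}
By factorization and translation invariance, $\Omega_\Whit$ is constructible for the diagonal stratification. Put
$$A_\mu=\RG(\Conf^\mu(\BR),\Omega^\mu_\Whit),$$
where $\Conf^\mu(\Xi)$ denotes the space of divisors supported in $\Xi\subset\BC$. By the contraction principle, $A_\mu$ is the hyperbolic stalk of \cite[Sect.~3.4]{Ga}.

Call $\Xi$ a \emph{rectangle} if it is the product of an open horizontal interval and a compact vertical one. Stretching in either direction preserves the diagonal stratification. Hence enlarging the open side induces an isomorphism on $\RG$, and so does shrinking the compact side, even to a point. Thus every rectangle computes $A_\mu$.

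Two rectangles side by side form an open subset of a third one, and extension by zero gives a product. Two rectangles one above the other form a closed subset of a third one, and restriction gives a coproduct. In both cases we must trivialize the twist in the factorization isomorphism.

\sssec{}
Write $F^*\Psi_\zeta=(F^2)^*\Psi_v$. By \eqref{e:gen}, the twist for a pair of divisors $(D,D')$ is the pullback of $\Psi_v$ under
$$\prod_{a\in D,\ b\in D'}(z_b-z_a)^{2\alpha_a\cdot\alpha_b}.$$
When $D$ is to the left of $D'$ or below it, trivialize this twist by the branch $\arg(z_b-z_a)\in(-\pi/2,\pi)$. These choices are multiplicative in $D$ and $D'$. So the product on $A=\bigoplus A_\mu$ is associative, and the coproduct $\Delta$ is coassociative.

Apply base change to a two-by-two array of rectangles. The two ways of composing a product and a coproduct use the same branches, except for the pair formed by the upper left and lower right rectangles. For that pair the arguments differ by $\pi$. Hence
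$$\Delta(xy)=\sum v^{\deg x_{(2)}\cdot\deg y_{(1)}}\,x_{(1)}y_{(1)}\otimes x_{(2)}y_{(2)},$$
where $\deg$ denotes the weight, and the vertical direction is oriented so that the exponent has the displayed sign. This is the twisted bialgebra axiom of \cite[1.2]{Lus}.

\begin{lem}\label{l:dict}
Let $\mu\neq0$, and let $A_+$ be the augmentation ideal of $A$.
\begin{itemize}
\item[(a)] $A_\mu$ is a finitely generated projective module in degree $0$.
\item[(b)] For any field $\kappa$ over $\sR$, the space of primitive elements of $A_\mu\otimes\kappa$ is $H^1(K_\mu\otimes^L\kappa)$.
\item[(c)] $(A_+/A_+^2)_\mu\simeq H^{-1}(T_\mu)$.
\end{itemize}
\end{lem}

\begin{proof}
Each $T_\nu$ is perfect, being the compactly supported cohomology of a rank one local system on a semialgebraic set. For $\nu\neq0$ it lies in $D^{\leq-1}$, by Proposition \ref{p:stalk} over the residue fields of $\sR$.

Decompose $\Conf^\mu(\BR)$ into cells according to the ordered list $(\mu_1,\dots,\mu_m)$ of the weights at the distinct points. Such a cell has dimension $m$ and contributes $\bigotimes_a(T_{\mu_a}[-1])$. So $A_\mu$ is perfect. Moreover, $H_c^{>0}(-,\Omega_\Whit)$ vanishes on every open subset of $\Conf^\mu(\BR)$. In particular $A_\mu\in D^{\leq0}$.

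Next decompose $\Conf^\mu(\BC)$ according to the ordered list of the weights on the distinct horizontal lines. This filters $K_\mu$ with subquotients $\bigotimes_a(A_{\mu_a}[-1])$. The stratum with $m=1$ is closed, so we get a triangle
$$C\to K_\mu\to A_\mu[-1].$$
Extend scalars to $\kappa$. By induction $C\in D^{\geq2}$, and by Theorem \ref{t:cost} $K_\mu\in D^{\geq1}$. Hence $A_\mu\otimes^L\kappa\in D^{\geq0}$ for every $\kappa$, which proves (a).

The same filtration now computes $K_\mu\otimes^L\kappa$ by a complex whose term of degree $m$ is $\bigoplus A_{\mu_1}\otimes\dots\otimes A_{\mu_m}\otimes\kappa$. Up to sign, its first differential is restriction from a strip to two horizontal lines, which is the reduced coproduct. This proves (b).

For (c), let $O\subset\Conf^\mu(\BR)$ be the complement of the cell with $m=1$. We have an exact sequence
$$H_c^0(O,\Omega_\Whit)\to A_\mu\to H^{-1}(T_\mu)\to0.$$
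The set $O$ is covered by the open sets
$$\Conf^\nu((-\infty,t))\times\Conf^{\mu-\nu}((t,\infty)),\qquad0<\nu<\mu,\quad t\in\BR.$$
By Mayer--Vietoris and the vanishing of $H_c^1$, their groups $H_c^0$ generate $H_c^0(O,\Omega_\Whit)$. So the image of the first arrow is $(A_+^2)_\mu$.
\end{proof}

\ssec{Proof of Theorem \ref{t:B}}

\sssec{}
Let $H=\bigoplus A_\mu^\vee$ be the dual twisted bialgebra. Choose a generator $e_i$ of the free rank one module $A_{\alpha_i}$, and let $\theta_i\in H_{\alpha_i}$ be the dual element.

First extend scalars to $\BQ(v)$. For $|\mu|\geq2$ we saw in the proof of Proposition \ref{p:perv} that $H^1(K_\mu)$ and $H^{-1}(T_\mu)$ then vanish. By Lemma \ref{l:dict}, $H\otimes\BQ(v)$ is generated by the $\theta_i$, and $A\otimes\BQ(v)$ is generated by the $e_i$.

Thus the free twisted bialgebra on the $\theta_i$ surjects onto $H\otimes\BQ(v)$. The kernel consists of the elements killed by all monomials in the $e_i$. These monomials compute the components of the fully iterated coproduct. So the kernel is the radical of Lusztig's form, and $H\otimes\BQ(v)=\ff$ by the definition of $\ff$ \cite[1.2.3--1.2.5]{Lus}. Since $H$ is projective, it is a subalgebra of $\ff$.

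\sssec{}
Let $|\supp\mu|\geq2$. By Theorem \ref{t:cost} and Lemma \ref{l:dict}(b), the multiplication map
$$\bigoplus_{0<\nu<\mu}H_\nu\otimes H_{\mu-\nu}\to H_\mu$$
is surjective over every residue field of $\sR$. Hence it is surjective, and $H$ is generated by the modules $H_{n\alpha_i}$.

By Proposition \ref{p:stalk}(b) and Lemma \ref{l:dict}(c), $A_{n\alpha_i}$ is generated by $e_i^n$. The bialgebra axiom gives
$$\langle\theta_i^n,e_i^n\rangle=\prod_{s=1}^n\frac{1-v^{2sd_i}}{1-v^{2d_i}}=v^{d_in(n-1)/2}\,[n]_i!.$$
So $\theta_i^{(n)}$ pairs with $e_i^n$ to a unit, and $H_{n\alpha_i}=\sR\,\theta_i^{(n)}$. Therefore $H=\sR\otimes_\CA\ff_\CA$. \qed

\section{Consequences for simple groups}\label{s:fin}

In this section $G$ is simple, and we return to the objects of \cite{Ga}.

\ssec{The dual lattice}

\sssec{}\label{sss:PBW}
Let $\ff_\CA^*\subset\ff$ be the lattice dual to $\ff_\CA$ under Lusztig's form. By Theorem \ref{t:B}, $A\simeq\ff_\CA^*$. Put $\theta_\beta^*=(1-v^{-2d_\beta})\theta_\beta$. We use the following facts; see \cite[Sects.~2.4 and 4]{BKM}.

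The ordered monomials in the $\theta_\beta^{(m)}$ form a basis of $\ff_\CA$, and the ordered monomials in the $\theta_\beta^*$ form a basis of $\ff_\CA^*$. Every non-simple positive coroot $\alpha$ can be written as a sum $\beta+\gamma$ of positive coroots such that
\begin{equation}\label{e:BKM}
\theta_\gamma\theta_\beta-v^{\beta\cdot\gamma}\theta_\beta\theta_\gamma=[m+1]\,\theta_\alpha,
\end{equation}
where $m$ is the largest integer for which $\beta-m\gamma$ is a coroot.

\sssec{}
Recall the contravariant equivalence $H\mapsto\Omega_H$ between Hopf algebras and perverse factorization algebras \cite[Sects.~3.4--3.6]{Ga}. It is defined in the classical topology with coefficients of characteristic $0$, and it extends to flat objects over $\se\hbart$. It respects duality and images. The $!$-fibers of $\Omega_H$ are the cohomology of $H$, and its $*$-fibers are the homology of $H^\vee$. Over $\se\hbarl$ it takes $\ff$ to $j_{!*}\oOmega$.

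\begin{cor}\label{c:OmH}
In this setting, for every $v\in\se^\times$, we have $\Omega^{\rm Lus}_{q,\Whit}\simeq\Omega_{\se\otimes\ff_\CA}$ and $\Omega^{\rm DK}_{q,\Whit}\simeq\Omega_{\se\otimes\ff_\CA^*}$. The same holds over $\se\hbart$.
\end{cor}

\begin{proof}
Let $H=\se\hbart\otimes_\CA\ff_\CA$, with $v$ deformed along with $\zeta$. In the weights $n\alpha_i$, the algebra $H^\vee$ is polynomial in one variable. So $\Omega_H|_U=j'_!\oOmega_\hbart$. The algebra $H/\hbar$ is generated in the weights $n\alpha_i$, so its first cohomology vanishes in all other weights. Hence $\Omega_H/\hbar$ has no subobject supported off $U$. By Lemma \ref{l:uniq}, $\Omega_H=\Omega_{\dv,\hbar}$. The proof of Theorem \ref{t:A} now gives the first isomorphism, and Verdier duality gives the second.
\end{proof}

\ssec{Proof of Theorem \ref{t:C}}

\sssec{}
The sub-top cohomology vanishing is the assertion that
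$$H^{-1}(T_\lambda)=H_c^{2|\lambda|-1}(S^0\cap S^{-,-\lambda},\CL)=0\qquad\text{for }|\lambda|\geq2.$$
For non-degenerate $q$ it is equivalent to the isomorphisms in the theorem \cite[Sects.~6.3, 6.5]{Ga}. Its failure for $(G_2,-1)$ is shown in \cite[Sects.~7.5, 7.6]{Ga}. For non-torsion $\zeta$ it holds by Proposition \ref{p:stalk}. For torsion $\zeta$, its validity in characteristic $0$ implies its validity over any ground field for the same order of $\zeta$ \cite[Sect.~7.1]{Ga}. So we may work in the classical topology.

\sssec{}
By Lemma \ref{l:dict}(c), the module $H^{-1}(T_\lambda)$ over $\CA$ is the weight $\lambda$ part of the indecomposables of $\ff_\CA^*$. Its formation commutes with specialization, because $T_\lambda\in D^{\leq-1}$. By Sect.~\ref{sss:PBW} it is zero unless $\lambda$ is a coroot $\alpha$, and then it is generated by $\theta_\alpha^*$. For non-simple $\alpha$, \eqref{e:BKM} shows that it is killed by
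$$[m+1]\,\frac{(1-\zeta^{d_\beta})(1-\zeta^{d_\gamma})}{1-\zeta^{d_\alpha}}.$$
Up to units of $\CA$ and the order of $\beta,\gamma$, the possibilities are as follows:
$$\begin{array}{c|c|c}
(d_\beta,d_\gamma,d_\alpha)&m&\text{annihilating element}\\ \hline
(1,1,1)&0&1-\zeta\\
(1,1,d)&d-1&1-\zeta\\
(1,d,1)\text{ or }(d,d,d)&0&1-\zeta^d\\
(1,1,1)\text{ in type }G_2&1&1-\zeta^2
\end{array}$$
If $\zeta^d\neq1$, each of these elements is non-zero in $\se$, except the last one when $\zeta=-1$. \qed

\medskip
In the classical topology this proves the vanishing with coefficients in any field.

\ssec{Proof of Theorem \ref{t:D}}

\sssec{}
Recall that $\Omega^{\rm sml}_{q,\Whit}$ is the direct image of the Goresky--MacPherson extension of $\CL[2|\lambda|]$ to the compactified Zastava space. We use two results of \cite[Sects.~5.4, 6.1, 6.7]{Ga}, both valid for every torsion $q$. First, $\Omega^{\rm sml}_{q,\Whit}$ is perverse. Second, the kernel of the map from the $!$-extension to the Goresky--MacPherson extension is filtered by convolutions of the latter with perverse sheaves on $\Conf$.

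Addition of divisors is finite, so the direct image of this kernel is perverse. Hence $\Omega^{\rm Lus}_{q,\Whit}\to\Omega^{\rm sml}_{q,\Whit}$ is surjective. Dually, $\Omega^{\rm sml}_{q,\Whit}\to\Omega^{\rm DK}_{q,\Whit}$ is injective. So $\Omega^{\rm sml}_{q,\Whit}$ is the image of the map $\Omega^{\rm Lus}_{q,\Whit}\to\Omega^{\rm DK}_{q,\Whit}$ that forgets supports.

\sssec{}
That map is also defined over $\BC\hbart$. By Corollary \ref{c:OmH}, it corresponds to a map of Hopf algebras
$$\BC\hbart\otimes\ff_\CA^*\to\BC\hbart\otimes\ff_\CA.$$
Both sides are torsion-free, and are generated in the weights $\alpha_i$ once $\hbar$ is inverted. So the map is determined by those weights.

In weight $\alpha_i$ it is given by $H_c^1\to H^1$ for the Gauss sheaf on $\BG_m$. The cone of this map is the cohomology of the Kummer sheaf on a punctured disc at $0$. The map is therefore multiplication by a unit times $1-v^{2d_i}$. After rescaling the generators by units, our map is thus induced by the inclusion $\ff_\CA^*\subset\ff_\CA$.

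Up to a unit of $\CA$, we have
$$\prod_\beta(\theta_\beta^*)^{m_\beta}=\Big(\prod_\beta\prod_{s=1}^{m_\beta}(1-v^{2sd_\beta})\Big)\prod_\beta\theta_\beta^{(m_\beta)}.$$
At $v^2=\zeta$ the scalar is non-zero exactly when $m_\beta<\ord(\zeta^{d_\beta})$ for all $\beta$. This identifies the image modulo $\hbar$ with the subalgebra in the theorem. Since $H\mapsto\Omega_H$ respects images, the theorem follows. \qed

\end{document}
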